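\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\uv}{\underline{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Hel}{\operatorname{Hel}}

\begin{document}

\begin{center}
{\LARGE\textbf{Cutoff and Gaussian profile for the Fredrickson--Andersen\\[4pt] one spin facilitated model at every density}}
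\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the one-dimensional Fredrickson--Andersen one spin facilitated model with an arbitrary density $q\in(0,1)$ of empty sites. On $[1,L]$ with empty boundary, we prove cutoff at time $L/(2v)$, with a window of exact order $\sqrt L$ and a Gaussian profile. Cutoff was previously known for $q$ above roughly $0.76$, without a profile. More generally, we express the distance to equilibrium from a given initial configuration in terms of the lengths of its occupied intervals. The main new ingredient is an entropy argument showing that the front advances at positive speed for every $q$. We also obtain, for every $q$, a central limit theorem with positive variance for the front, and exponential convergence to equilibrium on $\Z$.
\end{abstract}

\section{Introduction}

Kinetically constrained spin models (KCSM) are spin flip dynamics which were designed to imitate the slow relaxation of glasses. Each site is empty or occupied, and is resampled at rate one provided that its neighbourhood contains enough empty sites. In the one spin facilitated model of Fredrickson and Andersen \cite{FA84}, or FA-1f, one empty neighbour suffices, and a resampled site is empty with probability $q$. In the East model, the empty neighbour must lie on a prescribed side.

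Both models have a positive spectral gap for all $q$ \cite{AD02,CMRT08}, but neither is attractive, and their behaviour out of equilibrium is harder to describe. For the East model, orientation leads to a law of large numbers \cite{B13} and a central limit theorem \cite{GLM} for the front, which is the extreme empty site. The results for FA-1f have required $q$ to be large. Convergence to equilibrium was proved for $q>1/2$ in \cite{BCMRT}; see also \cite{MV}. Blondel, Deshayes and Toninelli \cite{BDT} obtained limit theorems for the front when $q>\bar q\approx0.76$, by comparison with a supercritical contact process. Martinelli, Shapira and Toninelli \cite[Conjectures 1 and 2]{MST} conjectured that the process on $\Z$ converges to equilibrium for every $q$ as soon as there is an empty site, and exponentially fast if the distance from the origin to such a site has an exponential tail. The first conjecture is still listed as open in \cite{GM}.

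A sequence of Markov chains has cutoff when its total variation distance to equilibrium falls from $1$ to $0$ in a time negligible compared with the mixing time \cite{AD86,LP}. Ganguly, Lubetzky and Martinelli \cite{GLM} established this for the East model. For FA-1f on $[1,L]$, Ertul \cite{E} proved cutoff at time $L/(2v)$ with window $O(\sqrt L)$ for $q>\bar q$, together with bounds on the mixing time from each initial configuration. Cutoff is expected for all $q$ \cite[Section 1.1]{MST}. For general KCSM, linear mixing time is known when $q$ is close to $1$ \cite{HT}. The recent results covering the whole open ergodic regime, on linear mixing \cite{C} and on cutoff for the North-East model \cite{LS}, concern oriented constraints.

Here we remove the restriction on $q$ from Ertul's theorem and replace its upper and lower bounds by an asymptotic formula for the distance to equilibrium. We also prove the two conjectures of \cite{MST}. As in \cite{E}, the ends of each occupied interval are treated as fronts moving towards each other. In place of the contact process we use a free energy, the relative entropy normalised to vanish on the fully occupied configuration. It is dissipated at a positive rate near a front, it is essentially nonpositive after a short time, and it is transported only diffusively. A region in which the front has spent a long time therefore has negative free energy and cannot become fully occupied again. This forces the front to advance.

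Section \ref{sec:2} contains the definitions and the main results. The entropy argument is in Section \ref{sec:3}, and relaxation from configurations without long occupied intervals is studied in Section \ref{sec:4}. Section \ref{sec:5} deals with the fluctuations of the front, using a coupling deferred to Appendix \ref{sec:app}. The main theorem is proved in Section \ref{sec:6}.

\section{Definitions and main results}\label{sec:2}

\subsection{FA-1f processes}

Fix $q\in(0,1)$ and let $p=1-q$. The letters $c,C$ stand for positive constants which depend only on $q$ and may change at each occurrence. A site $x$ is empty in $\s\in\{0,1\}^\Z$ if $\s(x)=0$, and occupied otherwise. We write $\mu$ for the product measure under which each site is occupied with probability $p$, on whichever set of sites is being considered. The symbols $\mu_x,\Var_x,\Cov_x$ refer to integration over $\s(x)$ alone. The FA-1f process on an interval $\Lambda\subset\Z$ has generator
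\[
\mathcal Lf=\sum_{x\in\Lambda}c_x\,(\mu_xf-f),\qquad c_x(\s)=1-\s(x-1)\s(x+1).
\]
Its law at time $t$ is denoted by $\mu^\s_t$, and $\|\cdot\|_I$ is the total variation distance between marginals on $I$. We use the following conventions.
\begin{itemize}
\item The sites outside $\Lambda$ are \emph{frozen}. Each component of $\Z\setminus\Lambda$ is either empty or occupied, and this is the boundary condition. We regard $\Lambda$ as part of the configuration: two configurations \emph{agree} on $I$ if they have the same values and the same frozen sites in $I$.
\item Initial configurations have at least one empty site, possibly frozen. The dynamics preserves this property.
\item For a finite interval $I$, let $\Omega_I^+$ be the event that $I$ contains an empty site, and let $\mu_I^+=\mu(\cdot\,|\,\Omega^+_I)$ on $\{0,1\}^I$. For finite $\Lambda$ the process is irreducible. Its reversible measure $\pi$ is $\mu$ if some boundary is empty, and $\mu^+_\Lambda$ otherwise. In both cases $\|\pi-\mu\|_\Lambda\le p^{|\Lambda|}$.
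\item $LO$ is the set of configurations with $\Lambda=\Z$ or $\Lambda=(-\infty,b]$ which have a leftmost empty site. This site $X(\s)$ is the \emph{front}. We put $X_t=X(\s_t)$ and $Z_t=X_0-X_t$, so that $Z_t$ is the advance of the front.
\item $\tilde\s$ is the translate of $\s\in LO$ with front at the origin, and $\tilde\mu_t^\s$ is the law of $\tilde\s_t$. The set $LO_0$ of these translates is compact for the topology of agreement on finite sets.
\end{itemize}
Finally, $\xi_x(\s)$ is the distance from $x$ to the nearest empty site, and
\[
\h(I,k)=\{\s:\ \xi_x(\s)\le k\text{ for all }x\in I\}.
\]

\subsection{Main results}

Let $\Lambda=[1,L]$ and $d_\s(t)=\|\mu_t^\s-\pi\|_\Lambda$. A \emph{cluster} of $\s$ is a maximal occupied subinterval $G$ of $\Lambda$. Let $b_G$ be its length and $n_G$ the number of empty sites adjacent to it. Thus $n_G=2$, unless $G$ touches an occupied boundary, in which case $n_G=1$. Put $\beta=\beta(\s)=\max_Gb_G/n_G$, with $\beta=0$ if there is no cluster. Let $\Phi$ be the standard normal distribution function.

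\begin{thm}\label{thm:main}
For every $q\in(0,1)$ there are $v,s,c,C>0$ such that, for all $L\ge2$, all boundary conditions, all initial configurations $\s$ and all $t>0$,
\begin{equation}\label{eq:main1}
\left|\,d_\s(t)-1+\prod_G\Phi\left(\frac{n_Gvt-b_G}{s\sqrt{n_Gt}}\right)\right|\le C\,\frac{(\log L)^{3/2}}{t^{1/20}},
\end{equation}
where the product runs over the clusters of $\s$. Moreover,
\begin{align}
d_\s\Big(\frac\beta v+C\sqrt{\beta\log L}+C\log L\Big)&\le \frac CL,\label{eq:main2}\\
d_\s\Big(\frac\beta v-\lambda\Big)&\ge1-Ce^{-c\lambda^2/\beta}\qquad\text{for }0<\lambda\le\beta/v.\label{eq:main3}
\end{align}
\end{thm}

The constants $v$ and $s^2$ are the speed and the asymptotic variance of the front. Formula \eqref{eq:main1} says that the distance to equilibrium is close to the probability that some cluster survives when the fronts are replaced by independent Brownian motions with drift.

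For empty boundaries, $\beta=B/2$, where $B$ is the length of the longest cluster. In that setting and for $q>\bar q$, \cite[Theorem 2.1]{E} gives the mixing time $B/(2v)+O(\sqrt B)$ when $B$ is of order $L$. For smaller $B$, the upper bound there is of order $\max(B,(\log L)^9)$, with a non-optimal constant. By \eqref{eq:main2} and \eqref{eq:main3}, cutoff takes place at $B/(2v)$ for every $q$ as soon as $B/\log L\to\infty$. Formula \eqref{eq:main1} gives the profile as soon as $B/(\log L)^{30}\to\infty$; we do not expect this last exponent to be optimal. Applied to a configuration with polynomially many longest clusters, it also shows that the term $\sqrt{\beta\log L}$ in \eqref{eq:main2} is needed.

Maximising over $\s$ yields the following.

\begin{thm}\label{thm:cutoff}
Let $q\in(0,1)$ and $d(t)=\max_\s d_\s(t)$. Let $n=2$ if both boundaries are empty, and $n=1$ otherwise. For every $\lambda\in\R$,
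\[
\lim_{L\to\infty}d\Big(\frac L{nv}+\lambda\sqrt L\Big)=\Phi\Big(-\frac{nv^{3/2}}{s}\,\lambda\Big).
\]
\end{thm}

Our last result implies Conjectures 1 and 2 of \cite{MST}, by integration over the initial configuration.

\begin{thm}\label{thm:Z}
Let $q\in(0,1)$ and $\Lambda=\Z$. There are $c,C>0$ such that, whenever $\s$ has an empty site in $[-ct,ct]$,
\[
\|\mu_t^\s-\mu\|_{[-ct,ct]}\le Ce^{-ct}.
\]
\end{thm}

\section{Entropy production and consequences}\label{sec:3}

\subsection{Graphical construction}

Attach to each site an independent Poisson clock of rate one, whose rings carry independent Bernoulli$(p)$ marks. At a ring at $x\in\Lambda$, the value at $x$ is replaced by the mark if $c_x=1$. The \emph{standard coupling} uses the same marked clocks for several processes.

An empty site can be filled only when it has an empty neighbour. Hence the front makes nearest neighbour jumps. It jumps to the left at rate $q$, and to the right at rate $p$ when it is not frozen and its right neighbour is empty. The number of its jumps up to time $t$ is dominated by a Poisson variable of mean $t$. Moreover,
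\begin{equation}\label{eq:V}
Z_t-\int_0^tV(\tilde\s_r)\,dr,\qquad\text{where }V(\om)=q-p\,\one\{0\text{ is not frozen and }\om(1)=0\},
\end{equation}
is a martingale with variance at most $t$.

\begin{lem}\label{lem:speed}
Let $r\ge8t$ be a positive integer.
\begin{enumerate}[label=(\alph*)]
\item Suppose that two processes agree initially on a possibly unbounded interval $[a,b]$ and use the same marked clocks there. With probability at least $1-2e^{-r}$, they agree on $[a+r,b-r]$ up to time $t$.
\item Suppose that $\om,\om'\in LO_0$ agree on $[0,R]$, with $R\ge2r$. Under the standard coupling, with probability at least $1-3e^{-r}$, the two fronts coincide at time $t$, they lie in $(-r,r)$, and $\tilde\om_t,\tilde\om'_t$ agree on $[0,R-2r]$.
\end{enumerate}
\end{lem}

\begin{proof}
A Poisson variable of mean $t$ is at least $r$ with probability at most $(et/r)^r\le e^{-r}$. A disagreement can reach $[a+r,b-r]$ only through successive rings at $r$ consecutive sites, starting from $a$ or from $b$. This gives (a). Part (b) follows from (a) and the bound on the number of jumps of the front.
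\end{proof}

In particular, the process seen from the front is a Feller process on the compact space $LO_0$.

\subsection{Functional inequalities}

We use the positivity of the spectral gap of the East model \cite{AD02,CMRT08} in the following form. For every $q\in(0,1)$ there is $C$ such that, for all $n$ and all functions $g$ on $\{0,1\}^{[1,n]}$,
\begin{equation}\label{eq:east}
\Var_\mu(g)\le C\sum_{x=1}^n\mu\big((1-\s(x+1))\Var_xg\big),\qquad\text{with }\s(n+1)=0.
\end{equation}
We also use three standard facts on finite spaces (see \cite{DSC}), where $\Ent_\rho(f)=\rho(f\log f)-\rho(f)\log\rho(f)$.
\begin{enumerate}[label=(F\arabic*)]
\item For a product measure $\rho=\otimes_i\rho_i$, one has $\Var_\rho(g)\le\sum_i\rho(\Var_{\rho_i}g)$ and $\Ent_\rho(f)\le\sum_i\rho(\Ent_{\rho_i}f)$.
\item For a positive probability measure $\rho$, one has $\Ent_\rho(g^2)\le(2+\log(1/\min\rho))\Var_\rho(g)$.
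\item If a chain reversible for $\rho$, with Dirichlet form $\mathcal E$ and semigroup $P_t$, satisfies $\Ent_\rho(g^2)\le\kappa\,\mathcal E(g)$ for all $g$, then $\|P_tg\|_2\le\|g\|_r$ for $r=1+e^{-4t/\kappa}$.
\end{enumerate}

For a finite interval $I=[a,b]$, let $c_x^I$ be the indicator that $x$ has an empty neighbour inside $I$, and set
\[
\D_I(g)=\sum_{x\in I}\mu(c_x^I\Var_xg).
\]
We need the following version of the Poincar\'e inequality for FA-1f.

\begin{lem}\label{lem:poincare}
There is $\gamma>0$ such that, for every $I=[a,b]$ and every function $g$ on $\{0,1\}^I$,
\[
\gamma\,\mu\big(\one_{\Omega_I^+}(g-m)^2\big)\le\D_I(g),\qquad\text{where }m=\mu(g\,|\,\s(a)=0).
\]
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(\one_{\Omega^+_I}\mu)$. Let $g_R$ and $g_L$ be the conditional expectations of $g$ given the position of the rightmost and of the leftmost empty site, respectively. Given that the rightmost empty site is $y$, the configuration on $[a,y-1]$ has law $\mu$. Applying \eqref{eq:east} there and summing over $y$ gives $\|g-g_R\|^2\le C\D_I(g)$. By symmetry the same holds for $g_L$.

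The event $\{\s(a)=0\}$ has conditional probability at least $q$ given the rightmost empty site, and $g_L=m$ on this event. Therefore
\[
\|g_R-m\|\le q^{-1/2}\|\one_{\{\s(a)=0\}}(g_R-g_L)\|\le q^{-1/2}\big(\|g-g_R\|+\|g-g_L\|\big).
\]
The triangle inequality concludes the proof.
\end{proof}

If $f$ is a probability density with respect to $\mu$ on $\{0,1\}^I$, we define its \emph{free energy} by
\[
F_I(f)=\mu(f\log f)-|I|\log(1/p).
\]
It vanishes when $I$ is almost surely fully occupied. Fix an integer $n_0\ge1$ with $p^{n_0}\le1/2$.

\begin{lem}\label{lem:static}
Let $I=[a,b]$, let $\rho=f\mu$ be a probability measure on $\{0,1\}^I$, and let $Y$ be the number of consecutive occupied sites at the left end of $I$. Then
\begin{align}
\D_I(\sqrt f)&\ge c\,\rho(\Omega_I^+)-C\rho(\s(a)=0),\label{eq:st1}\\
F_I(f)&\le C\,\D_I(\sqrt f)\qquad\text{if }|I|\ge n_0,\label{eq:st2}\\
F_I(f)&\ge-\log(1/p)\,\rho(|I|-Y)-\log(|I|+1).\label{eq:st3}
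\end{align}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:poincare} to $g=\sqrt f$. We get $\rho(\Omega_I^+)\le2\gamma^{-1}\D_I(\sqrt f)+2m^2$, and $m^2\le\rho(\s(a)=0)/q$ by Jensen's inequality. This is \eqref{eq:st1}.

For \eqref{eq:st2}, divide $I$ into intervals $B$ with lengths in $[n_0,2n_0)$, and write $\mu_B$ for integration over $B$. The partition into $\Omega_B^+$ and the fully occupied configuration gives
\[
\Ent_{\mu_B}(f)=\Ent_{\mu_B}\big(\mu_B(f\,|\,\one_{\Omega_B^+})\big)+\mu(\Omega_B^+)\Ent_{\mu_B^+}(f).
\]
Both atoms of the partition have mass at least $p^{|B|}$, because $p^{|B|}\le1/2$. The first term is thus at most $|B|\log(1/p)\,\mu_B(f)$. The second is at most $C\sum_{x\in B}\mu_B(c_x^B\Var_x\sqrt f)$, by (F2) and Lemma \ref{lem:poincare}. Now integrate, sum over $B$, and use (F1) and $c_x^B\le c_x^I$.

Finally, $\mu(p^{-Y})\le|I|+1$. The entropy inequality $\rho(g)\le\mu(f\log f)+\log\mu(e^g)$, with $g=Y\log(1/p)$, gives \eqref{eq:st3}.
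\end{proof}

\subsection{The front advances}

Consider the process on $\Z$ with an arbitrary initial law. Let $f_n=f_n(t)$ be the density of its marginal on $I_n=[-n,n]$ at time $t$, and put $F_n(t)=F_{I_n}(f_n)$ and $D_n(t)=\D_{I_n}(\sqrt{f_n})$. Both are $O(n)$. For $\ell\ge2$, let $N$ be independent of the process, with
\[
\P(N=n)=\ell^{-1}(1-1/\ell)^{n-n_0},\qquad n\ge n_0.
\]
Set $\bar F(t)=\E F_N(t)$ and $\bar D(t)=\E D_N(t)$.

The next lemma follows the method of Holley and Stroock \cite{HS}, in which the entropy flux through a boundary is bounded by the square root of the dissipation there. Time-dependent versions with exponential weights appear in the work of Fritz \cite{F}, and the method was adapted to stationary measures of KCSM in \cite{MST}.

\begin{lem}\label{lem:flow}
For $0\le t\le t'$,
\[
\bar F(t')-\bar F(t)\le-\int_t^{t'}\bar D(r)\,dr+\frac{2(t'-t)}\ell.
\]
\end{lem}

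\begin{proof}
We may assume that all the $f_n$ are bounded below by some $\varepsilon>0$. Indeed, one can mix the initial law with the stationary law $\mu$ in proportion $\varepsilon$, and let $\varepsilon\to0$ at the end by dominated convergence. Then
\[
F_n'=\mu(f_{n+1}\mathcal L\log f_n)=-\sum_{x\in I_n}\mu\big(c_x\Cov_x(f_{n+1},\log f_n)\big).
\]
Write $c_x=c_x^{I_n}+e_x$. The function $e_x$ is an indicator, does not depend on $\s(x)$, and vanishes unless $x=\pm n$. In the terms containing $c_x^{I_n}$ we may replace $f_{n+1}$ by $f_n$. Their total is at most $-4D_n$, since $(y-z)(\log y-\log z)\ge4(\sqrt y-\sqrt z)^2$.

For $x=\pm n$, put $\delta_x=\mu(e_x\Var_x\sqrt{f_{n+1}})$ and $g=\mu(e_xf_{n+1}\,|\,\s|_{I_n})$, so that $0\le g\le f_n$. The function $(y,z)\mapsto(\sqrt y-\sqrt z)^2$ is convex. Jensen's inequality therefore gives
\begin{equation}\label{eq:convex}
\mu(\Var_x\sqrt g)\le\delta_x,\qquad D_n+\delta_{-n}+\delta_n\le D_{n+1}.
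\end{equation}
Let a superscript indicate the value assigned to $\s(x)$. We claim that
\[
-(g^1-g^0)(\log f_n^1-\log f_n^0)\le2\big|\sqrt{g^1}-\sqrt{g^0}\big|\sqrt{f_n^0+f_n^1}.
\]
By symmetry we may assume $f_n^1\ge f_n^0$, and then only the case $g^0>g^1$ matters. In this case $g^0-g^1\le2\sqrt{f_n^0}\,(\sqrt{g^0}-\sqrt{g^1})$ and $\log(f_n^1/f_n^0)\le\sqrt{f_n^1/f_n^0}$, which proves the claim. Since $pq\,\mu(f_n^0+f_n^1)\le1$, the Cauchy--Schwarz inequality yields
\[
-\mu\big(e_x\Cov_x(f_{n+1},\log f_n)\big)=-\mu\big(\Cov_x(g,\log f_n)\big)\le2\sqrt{\delta_x}.
\]
Together with \eqref{eq:convex}, this shows that
\[
F_n'\le-4D_n+3\sqrt{D_{n+1}-D_n}.
\]
The law of $N$ satisfies $\E(D_{N+1}-D_N)\le\bar D/(\ell-1)$. Hence the right-hand side has average at most
\[
-4\bar D+3\sqrt{\bar D/(\ell-1)}\le-\bar D+2/\ell.
\]
It remains to integrate in time.
\end{proof}

\begin{prop}\label{prop:drift}
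Every stationary law $\nu$ of the process seen from the front satisfies $\nu(V)>0$. Consequently, there is $T>0$ such that $\E_\om Z_T\ge1$ for all $\om\in LO_0$.
\end{prop}

\begin{proof}
The stationary laws form a nonempty compact convex set, so the minimum of $\nu(V)$ is attained at an extreme point $\nu$. The corresponding stationary process is ergodic. Suppose that $u=-\nu(V)\ge0$.

For each boundary condition, the elements of $LO_0$ with $\Lambda\ne\Z$ can be identified with the configurations on $(-\infty,0]$ having finitely many empty sites. On these the process is a non-explosive irreducible countable chain. It has the reversible measure $(q/p)^{\#\{\text{empty sites in }\Lambda\}}$, of infinite mass, and hence no stationary probability. So $\nu$ is concentrated on $\{\Lambda=\Z\}$.

Start the process on $\Z$ from $\nu$. By \eqref{eq:V} and the ergodic theorem, $X_t/t\to u$ in $L^2$. Fix $K>0$ and let $\ell\to\infty$. Then $N/\ell$ converges in law, and with its mean, to a standard exponential variable. We make three observations.

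First, Lemma \ref{lem:flow} and $|\bar F|\le C\ell$ give $\int_0^{\sqrt\ell}\bar D\le C\ell$. Hence $\bar D(t_0)\le C\sqrt\ell$ for some $t_0\le\sqrt\ell$. By \eqref{eq:st2},
\begin{equation}\label{eq:obs1}
\bar F(t_0)\le C\sqrt\ell.
\end{equation}

Second, \eqref{eq:st1} gives $\bar D(t)\ge c\,\P(|X_t|\le N)-C\,\P(X_t\le-N)$. At $t=r\ell$ the right-hand side tends to $ce^{-ur}$. By Fatou's lemma,
\begin{equation}\label{eq:obs2}
\liminf_{\ell\to\infty}\frac1\ell\int_{t_0}^{K\ell}\bar D(t)\,dt\ge c\int_0^Ke^{-ur}\,dr\ge cKe^{-uK}.
\end{equation}

Third, in the interval $I_n$ we have $|I_n|-Y\le(n+1-X_t)_+$. Since $\ell^{-1}\E(N+1-X_{K\ell})_+\to e^{-uK}$, inequality \eqref{eq:st3} gives
\begin{equation}\label{eq:obs3}
\liminf_{\ell\to\infty}\frac{\bar F(K\ell)}\ell\ge-\log(1/p)\,e^{-uK}.
\end{equation}

Insert \eqref{eq:obs1}--\eqref{eq:obs3} in Lemma \ref{lem:flow}, applied between the times $t_0$ and $K\ell$. We obtain $cK\le\log(1/p)$, with $c$ independent of $K$. This is false for large $K$, and the first assertion follows.

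If the second assertion failed, there would be for each integer $T$ some $\om_T$ with $\int_0^T\tilde\mu_t^{\om_T}(V)\,dt<1$. A limit point of the laws $T^{-1}\int_0^T\tilde\mu_t^{\om_T}dt$ is stationary by the Feller property, and it would satisfy $\nu(V)\le0$.
\end{proof}

\subsection{Zeros Lemmas}

The following estimate was proved for $q>1/2$ in \cite[Proposition 4.1]{BCMRT}. Proposition \ref{prop:drift} extends it to all $q$.

\begin{lem}[Zeros Lemma]\label{lem:zeros}
There are $\theta,\uv>0$ such that, for every interval $\Lambda$, every $\s$, every $x\in\Lambda$ and every $t\ge0$,
\[
\E_\s e^{\theta\xi_x(\s_t)}\le C+Ce^{\theta(\xi_x(\s)-2\uv t)}.
\]
\end{lem}

\begin{proof}
The distance $\xi_x$ increases by one unit at a time, at rate at most one. So $\xi_x(\s_t)-\xi_x(\s)$ is dominated by a Poisson variable of mean $t$.

Take $T$ from Proposition \ref{prop:drift}. Let $m=\xi_x(\s)$ and suppose that $r=\lfloor m/2\rfloor\ge8T$. By symmetry we may assume that $x+m$ is empty. Let $\s'\in LO$ agree with $\s$ on $[x,\infty)$, and be occupied and unfrozen to the left of $x$. Its front starts at $x+m$; let $Z$ be its advance. By Lemma \ref{lem:speed}(a) and the bound on the jumps of the front, this front is an empty site of $\s_T$ at time $T$, except with probability $3e^{-r}$. In that case $\xi_x(\s_T)\le m-Z_T$. For $\theta\le1$, the Cauchy--Schwarz inequality gives
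\[
\E_\s e^{\theta(\xi_x(\s_T)-m)}\le\E e^{-\theta Z_T}+Ce^{-r/2}\le1-\theta+C\theta^2+Ce^{-r/2}.
\]
For $\theta$ small, this is at most $1-\theta/2$ whenever $m$ exceeds some $m_0$. The Poisson bound handles $m\le m_0$. Thus, for all $\s$,
\[
\E_\s e^{\theta\xi_x(\s_T)}\le(1-\theta/2)e^{\theta\xi_x(\s)}+C.
\]
Iterate this inequality, and use the Poisson bound on the last incomplete time interval.
\end{proof}

\begin{lem}[Zeros Lemma II]\label{lem:zeros2}
Let $T_x$ be the first time at which $x$ is empty. For all $\Lambda,\s,x,t$ and $k\ge0$,
\begin{equation}\label{eq:visited}
\P_\s(T_x\le t,\ \xi_x(\s_t)>k)\le Ce^{-\theta k}\,\P_\s(T_x\le t).
\end{equation}
Moreover, for all $\om\in LO_0$,
\begin{equation}\label{eq:behind}
\P_\om(Z_t<\uv t)\le Ce^{-ct},\qquad\P_\om\big(\om_t\notin\h([X_t,0],k)\big)\le C(1+t)e^{-\theta k}.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{eq:visited}, apply the strong Markov property at $T_x$ and Lemma \ref{lem:zeros}. The first part of \eqref{eq:behind} follows from Lemma \ref{lem:zeros} at $x=-\lceil2\uv t\rceil$. For the second part, every $x\in[X_t,0]$ satisfies $T_x\le t$, and $\sum_{x\le0}\P_\om(T_x\le t)\le1+t$. So it suffices to sum \eqref{eq:visited} over $x\le0$.
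\end{proof}

\section{Relaxation results}\label{sec:4}

We show that a configuration in $\h(\Lambda,k)$ relaxes in time $O(k)$, even when $|\Lambda|$ is exponential in $k$.

\begin{prop}\label{prop:relax}
There is $C_0\ge1$ with the following property. Let $\Lambda$ be a finite interval with any boundary condition, and let $k\ge1$ be an integer with $C_0\log|\Lambda|\le k\le|\Lambda|/4$. If $\s\in\h(\Lambda,k)$ and $t\ge C_0k$, then
\[
\|\mu_t^\s-\mu\|_\Lambda\le Ce^{-ck}.
\]
\end{prop}

We start with a weaker bound, obtained by the method of \cite{BCMRT}. Divide $\Lambda$ into intervals $B$ with lengths in $[4k,8k)$, called \emph{blocks}. The \emph{restricted chain} is the FA-1f process in which any jump that would fill a block completely is suppressed. It is reversible for $\mu^*=\otimes_B\mu_B^+$. A jump at $x\in B$ with $c_x^B=1$ is never suppressed. By Lemma \ref{lem:poincare}, the Dirichlet form of the restricted chain therefore satisfies
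\begin{equation}\label{eq:blockgap}
\mathcal E(g)\ge\gamma\sum_B\mu^*(\Var_{\mu_B^+}g).
\end{equation}
Let $\mu_t^{*\s}$ be its law at time $t$.

\begin{lem}\label{lem:relax0}
If $k\ge1$, $|\Lambda|\ge4k$ and $\s\in\h(\Lambda,k)$, then
\begin{align}
\|\mu_t^\s-\mu_t^{*\s}\|_\Lambda+\|\mu-\mu^*\|_\Lambda&\le C(1+t)|\Lambda|e^{-ck},\label{eq:restr}\\
\|\mu_t^{*\s}-\mu^*\|_\Lambda&\le\exp\big(C|\Lambda|e^{-ct/k}-ct\big).\label{eq:hyper}
\end{align}
\end{lem}

\begin{proof}
Choose $x_B\in B$ at distance at least $2k-1$ from both end sites of $B$. Since $\xi_{x_B}(\s)\le k$, each block initially contains an empty site. A block can become full only when its unique empty site is an end site, which implies $\xi_{x_B}\ge2k-1$. By Lemma \ref{lem:zeros}, the probability that some block becomes full before time $t$ is at most
\[
\int_0^t\sum_B\P_\s(\xi_{x_B}(\s_r)\ge2k-1)\,dr\le Ct|\Lambda|e^{-\theta k}.
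\]
Also $\|\mu-\mu^*\|_\Lambda\le|\Lambda|p^{4k}$. This proves \eqref{eq:restr}.

By \eqref{eq:blockgap}, (F1) and (F2), the restricted chain has spectral gap at least $\gamma$ and satisfies (F3) with $\kappa=Ck$. The initial density has $L^r(\mu^*)$ norm at most $e^{C|\Lambda|(r-1)}$. Using (F3) up to time $t/2$ and the spectral gap afterwards gives \eqref{eq:hyper}.
\end{proof}

Lemma \ref{lem:relax0} proves Proposition \ref{prop:relax} when $|\Lambda|=O(k)$. For larger volumes we use the following observation. If the law is nearly at equilibrium outside each of $A$ disjoint sets, then the remaining relaxation takes place at rate $\gamma A$ instead of $\gamma$.

It is convenient to use the Hellinger distance, $\Hel^2(\rho,\rho')=\sum_\s(\sqrt{\rho(\s)}-\sqrt{\rho'(\s)})^2$. It decreases on taking marginals, its square is subadditive for product measures, and the total variation distance lies between $\Hel^2/2$ and $\Hel$.

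\begin{lem}\label{lem:accel}
Let $S_1,\dots,S_A$ be disjoint unions of blocks. Let $f_t\mu^*$ be the law of the restricted chain at time $t$, for some initial law. Suppose that, for all $a\le A$ and $t\le\tau$, the marginals of $f_t\mu^*$ and $\mu^*$ on $\Lambda\setminus S_a$ satisfy $\Hel^2\le\delta$. Then
\[
\Hel^2(f_\tau\mu^*,\mu^*)\le C(1+A\tau)\delta+Ce^{C|S_1|-2\gamma A\tau}.
\]
\end{lem}

\begin{proof}
Let $g^a$ denote the $\mu^*$-average of $g$ over $S_a$, and set $U_t^a=\{f_t^a>4\}$. For $z>4$ we have $z\le4(\sqrt z-1)^2$, and for $0\le z\le4$ we have $z^2\le2z-1+9(\sqrt z-1)^2$. Hence
\begin{equation}\label{eq:U}
\mu^*(\one_{U_t^a}f_t)\le4\delta,\qquad\mu^*\big(\one_{(U_t^a)^c}(f_t^a)^2\big)\le1+9\delta.
\end{equation}
Kill the chain at time $0$ on $U_0^1$, and afterwards at rate $\gamma\sum_a\one_{U_t^a}$. The density $g_t$ of the surviving chain satisfies $0\le g_t\le f_t$. By \eqref{eq:U}, the lost mass $m=\mu^*(f_\tau-g_\tau)$ is at most $4\delta(1+\gamma A\tau)$.

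Put $y(t)=\mu^*(g_t^2)$. By \eqref{eq:blockgap} and (F1), $\mathcal E(g_t)\ge\gamma\sum_a\big[y-\mu^*((g_t^a)^2)\big]$. The event $U_t^a$ does not depend on the sites of $S_a$, so $\mu^*(\one_{U_t^a}g_t^2)\ge\mu^*(\one_{U_t^a}(g_t^a)^2)$. Thus, for almost every $t$,
\begin{align*}
y'&=-2\mathcal E(g_t)-2\gamma\sum_a\mu^*(\one_{U_t^a}g_t^2)\\
&\le-2\gamma\sum_a\Big[y-\mu^*\big(\one_{(U_t^a)^c}(g_t^a)^2\big)\Big]\le-2\gamma A(y-1-9\delta).
\end{align*}
Since $f_0\le e^{C|S_1|}f_0^1$, we have $y(0)\le\max g_0\le4e^{C|S_1|}$. Consequently $y(\tau)\le1+9\delta+4e^{C|S_1|-2\gamma A\tau}$. Finally,
\[
\Hel^2(f_\tau\mu^*,\mu^*)\le2\mu^*(f_\tau-g_\tau)+2\mu^*((g_\tau-1)^2)=6m+2(y(\tau)-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relax}]
We choose constants $C_1$, $A_0$ and $K\ge1$, in this order. Set
\[
T=Kk,\quad R=\lceil8T\rceil,\quad A_{i+1}=\lfloor A_i^{3/2}\rfloor,\quad M_i=14A_iR,\quad\tau_i=\frac{C_1R}{\sqrt{A_i}},
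\]
and let $t_0=T/2$ and $t_{i+1}=t_i+\tau_i$. We take the integer $A_0$ so large that $A_{i+1}\ge A_i^{4/3}$ and $\sum_i\tau_i\le T/2$. This choice does not depend on $K$ or $k$. Let $\delta_i$ be the supremum of $\Hel^2(\mu_t^\s,\mu)$ over $t\in[t_i,T]$, over intervals $\Lambda$ with $4k\le|\Lambda|\le M_i$, over boundary conditions, and over $\s\in\h(\Lambda,k)$. Since $M_0\le126A_0T$, Lemma \ref{lem:relax0} gives $\delta_0\le Ce^{-ck}$ if $K$ is large enough. We claim that
\begin{equation}\label{eq:rec}
\delta_{i+1}\le CM_{i+1}^2(\delta_i+e^{-ck}).
\end{equation}

Let $M_i<|\Lambda|\le M_{i+1}$. Group consecutive blocks into \emph{cells} with lengths in $[3R,7R]$. There are at least $2A_i$ cells. For $1\le a\le A_i$, let $S_a$ be the union of the cells whose index is congruent to $a$ modulo $A_i$. Then $|S_a|\le70R\sqrt{A_i}$.

Fix $a$ and remove the central site of each cell of $S_a$. This cuts $\Lambda$ into intervals with lengths in $[4k,M_i]$. On each of them run the FA-1f process from the restriction of $\s$, with empty boundary at the cuts and the original boundary at the ends of $\Lambda$. These processes use disjoint sets of clocks, so they are independent. Each of them is covered by the definition of $\delta_i$. By Lemma \ref{lem:speed}(a), they agree with the original process on $\Lambda\setminus S_a$ up to time $T$, except with probability $2|\Lambda|e^{-R}$.

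In view of \eqref{eq:restr}, the hypothesis of Lemma \ref{lem:accel} thus holds throughout $[t_i,T]$, with $\delta=CM_{i+1}(\delta_i+e^{-ck})$. Apply that lemma on $[t-\tau_i,t]$, for $t\in[t_{i+1},T]$. We have $A_i\tau_i=C_1R\sqrt{A_i}\le CM_{i+1}$, and the exponential term is at most $Ce^{-R}$ if $C_1$ is large enough. Using \eqref{eq:restr} once more gives \eqref{eq:rec}.

Now take $\Lambda$ as in the proposition, and let $j$ be minimal with $M_j\ge|\Lambda|$. We may assume $j\ge1$. Then $A_j\le|\Lambda|^{3/2}$, so $\prod_{i\le j}A_i\le A_j^4\le|\Lambda|^6$. Also $j\le C\log(k+1)$, because $\log|\Lambda|\le k$. Iterating \eqref{eq:rec} gives
\[
\delta_j\le C(Ck)^{2j}|\Lambda|^{12}e^{-ck}\le Ce^{-ck/2}
\]
if $C_0$ is large enough. This proves the bound at time $T$. We take $C_0\ge K$. The bound extends to later times because the distance to $\pi$ is nonincreasing and $\|\pi-\mu\|_\Lambda\le p^{4k}$.
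\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
We may assume that $t$ is large. Let $J=[-\uv t/2,\uv t/2]$ and suppose that $\s$ has an empty site in $J$. Put $k=\lceil\varepsilon t\rceil$ and $t'=t-C_0k$, where $\varepsilon$ is small enough that $t'\ge t/2$ and $8C_0k\le\uv t/8$. By Lemma \ref{lem:zeros}, $\s_{t'}\in\h(J,k)$ except with probability $Cte^{-\theta k}$. From time $t'$ on, compare the process with the process on $J$ with empty boundary. By Lemma \ref{lem:speed}(a), they agree on $[-\uv t/4,\uv t/4]$ at time $t$, except with probability $Ce^{-ct}$. Proposition \ref{prop:relax}, applied on $J$, concludes the proof.
\end{proof}

\section{Central limit theorem for the front}\label{sec:5}

For $q>\bar q$, the central limit theorem is due to \cite{BDT}, and its uniformity in the initial configuration to \cite{E}. In those statements the variance may vanish. We need it to be positive, and we need quantitative bounds.

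\begin{thm}\label{thm:clt}
Let $q\in(0,1)$. There are $v,s>0$ such that, for all $\om\in LO_0$, $t\ge0$ and $\lambda>0$,
\begin{gather}
|\E_\om Z_t-vt|\le C,\qquad\big|\E_\om(Z_t-vt)^2-s^2t\big|\le C(1+\sqrt t),\label{eq:moments}\\
\P_\om\Big(\sup_{r\le t}|Z_r-vr|\ge\lambda\Big)\le C\exp\Big(-\frac{c\lambda^2}{t+\lambda}\Big).\label{eq:conc}
\end{gather}
Moreover, $\P_\om(Z_t\le vt+xs\sqrt t)\to\Phi(x)$ as $t\to\infty$, uniformly in $x$ and $\om$.
\end{thm}

The proof rests on the following result, which is proved in Appendix \ref{sec:app}.

\begin{thm}\label{thm:ergo}
Let $q\in(0,1)$. The process seen from the front has a unique stationary law $\nu$. There is $\alpha>0$ such that, for all $\om\in LO_0$ and $t\ge0$,
\[
\|\tilde\mu_t^\om-\nu\|_{[0,\uv t/4]}\le Ce^{-ct^\alpha}.
\]
\end{thm}

\subsection{A Gaussian comparison}

We use Lindeberg's replacement method, in a form which will later apply to many fronts at once.

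\begin{lem}\label{lem:lind}
Let $Y_1,\dots,Y_N$ be random vectors in $\R^m$ adapted to a filtration $(\mathcal F_j)$. Let $Y_1',\dots,Y_N'$ be independent centred Gaussian vectors with covariance $\Sigma$. Suppose that $\E\|Y'_1\|_\infty^3\le a_3$ and that, for all $j,i,i'$,
\[
|\E(Y_{j,i}\,|\,\mathcal F_{j-1})|\le a_1,\quad|\E(Y_{j,i}Y_{j,i'}\,|\,\mathcal F_{j-1})-\Sigma_{ii'}|\le a_2,\quad\E(\|Y_j\|_\infty^3\,|\,\mathcal F_{j-1})\le a_3.
\]
Let $\psi$ be a bounded $C^3$ function such that $\sum_{i_1,\dots,i_r}|\partial_{i_1}\cdots\partial_{i_r}\psi|\le K_r$ everywhere, for $r=1,2,3$. Then
\[
\Big|\E\psi\Big(\sum_jY_j\Big)-\E\psi\Big(\sum_jY'_j\Big)\Big|\le N(K_1a_1+K_2a_2+K_3a_3).
\]
\end{lem}

\begin{proof}
Take the $Y'_j$ independent of $\mathcal F_N$, and set $U_j=\sum_{i<j}Y_i+\sum_{i>j}Y_i'$. The difference equals $\sum_j\E[\psi(U_j+Y_j)-\psi(U_j+Y_j')]$. Expand both terms to second order at $U_j$, and condition on $\mathcal F_{j-1}$ and $(Y'_i)_{i>j}$. The remainders are bounded by $K_3\|Y_j\|_\infty^3/6$ and $K_3\|Y'_j\|_\infty^3/6$.
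\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}

Set $v=\nu(V)$, which is positive by Proposition \ref{prop:drift}. By Theorem \ref{thm:ergo}, the function
\[
h(\om)=\int_0^\infty\big(\tilde\mu_t^\om(V)-v\big)\,dt
\]
is bounded. By \eqref{eq:V} and the Markov property,
\[
M_t=Z_t-vt+h(\tilde\om_t)-h(\om)
\]
is a martingale. This gives the first bound in \eqref{eq:moments}.

Suppose that $\om,\om'$ agree on $[0,R]$. In the integral defining $h$, use Lemma \ref{lem:speed}(b) for $t\le R/32$ and Theorem \ref{thm:ergo} for larger $t$. This gives $|h(\om)-h(\om')|\le Ce^{-cR^\alpha}$. In particular, $h$ is continuous and $M$ is right-continuous.

Given the past, an increment of $M$ over a unit time is dominated in absolute value by a constant plus a Poisson variable of mean one. Hence $\E_\om e^{zM_n}\le e^{Cz^2n}$ for $|z|\le1$ and integer $n$. Doob's inequality and optimisation over $z$ give \eqref{eq:conc}.

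Let $\Gamma(\om)=\E_\om M_1^2$. This function is bounded. Lemma \ref{lem:speed}(b) and the estimate on $h$ show that $|\Gamma(\om)-\Gamma(\om')|\le Ce^{-cR^\alpha}$ when $\om,\om'$ agree on $[0,R]$. By Theorem \ref{thm:ergo}, it follows that $|\tilde\mu_j^\om(\Gamma)-\nu(\Gamma)|\le Ce^{-cj^\alpha}$. Setting $s^2=\nu(\Gamma)$, we obtain
\[
\E_\om M_n^2=\sum_{j=0}^{n-1}\tilde\mu_j^\om(\Gamma)=s^2n+O(1).
\]
Since $h$ is bounded, the second bound in \eqref{eq:moments} follows.

If $s=0$, then $\E_\nu M_n^2=0$, so that $|Z_n-vn|\le2\|h\|_\infty$ almost surely under $\P_\nu$, for every $n$. But $Z_n=0$ with probability at least $e^{-n}$, and $v>0$. Hence $s>0$.

Finally, divide $[0,t]$ into $N=\lfloor t^{1/3}\rfloor$ intervals of length $\Delta=t/N$. Let $Y_j$ be the increments of $Z_r-vr$ over these intervals. By \eqref{eq:moments} and \eqref{eq:conc}, Lemma \ref{lem:lind} applies with $\Sigma=s^2\Delta$, $a_1=C$, $a_2=C\sqrt\Delta$ and $a_3=C\Delta^{3/2}$. For a smooth compactly supported function of $(Z_t-vt)/\sqrt t$, the resulting error is $O(t^{-1/6})$, uniformly in $\om$. This proves the last assertion.\qed

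\section{Cutoff for FA-1f}\label{sec:6}

Throughout this section, $\Lambda=[1,L]$ and the initial configuration $\s$ is fixed. We first compare $d_\s(t)$ with the probability that some cluster survives, and then estimate this probability.

\subsection{Evolution of the clusters}

We describe the ends of the clusters by auxiliary fronts, as in \cite{E}. Suppose that the site $y$ just to the right of a cluster $G$ is empty. Consider the process on $(-\infty,L]$ which initially agrees with $\s$ on $[y,\infty)$ and is occupied to the left of $y$. We call its front a \emph{front of $G$}. If the site just to the left of $G$ is empty, we make the reflected construction. All these processes use the same marked clocks as $(\s_t)$.

Thus $G$ has $n_G$ fronts $e$. The advance $Z^e_t$ of each one, counted positively into $G$, satisfies Theorem \ref{thm:clt}. Define
\[
W_G(t)=b_G-\sum_{e\text{ front of }G}Z_t^e,\qquad\tau_G=\inf\{t:W_G(t)\le0\},\qquad\tau=\max_G\tau_G,
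\]
with $\tau=0$ if there is no cluster. For $t<\tau_G$, let $G_t$ be the interval strictly between the two fronts of $G$, or between its only front and the occupied boundary. It has length $W_G(t)$.

\begin{lem}\label{lem:cluster}
For $t<\tau_G$, the interval $G_t$ is a cluster of $\s_t$. Every site of $G$ is empty at some time in $[0,\tau_G]$.
\end{lem}

\begin{proof}
We check by induction on the rings that, before $\tau_G$, the right auxiliary process agrees with $\s_t$ on $G_t$ and to its right, and symmetrically for the left one.

A ring to the right of $G_t$ has the same effect in $\s_t$ and in the right process, and no effect in the left process. The same is true of a ring at the right end of $G_t$ if $|G_t|\ge2$. Rings on the left side are symmetric. Rings in the interior of $G_t$ have no effect, nor do rings next to an occupied boundary when $|G_t|\ge2$. If $G_t$ is a single site, a ring there with mark $0$ empties it in all the processes, and $\tau_G$ is reached. This completes the induction. It also shows that a site leaves $G_t$ only by becoming empty.
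\end{proof}

\begin{lem}\label{lem:sandwich}
For every integer $k$ with $C_0\log L\le k\le L/4$ and every $t\ge0$,
\begin{align*}
d_\s(t+C_0k)&\le\P(\tau>t)+CLe^{-ck},\\
d_\s(t)&\ge\P\Big(\exists G:\ \min_{r\le t}W_G(r)\ge k\Big)-Lp^k.
\end{align*}
\end{lem}

\begin{proof}
On $\{\tau\le t\}$, every $x\in\Lambda$ has $T_x\le t$. By \eqref{eq:visited}, $\P(\tau\le t,\ \s_t\notin\h(\Lambda,k))\le CLe^{-\theta k}$. The first bound now follows from Proposition \ref{prop:relax}. On the event in the second bound, $\s_t$ has $k$ consecutive occupied sites in $\Lambda$. Under $\pi$, this has probability at most $Lp^k$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main2} and \eqref{eq:main3}]
For \eqref{eq:main2} we may assume that $L$ is large. Let $t=\beta/v+K(\sqrt{\beta\log L}+\log L)$. If $K$ is a large constant, \eqref{eq:conc} gives $\P(Z_t^e<\beta)\le CL^{-2}$ for each front $e$. There are at most $2L$ fronts, and $\tau\le t$ if all of them have $Z_t^e\ge\beta$. Apply Lemma \ref{lem:sandwich} with $k=\lceil K\log L\rceil$.

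For \eqref{eq:main3}, note that $\lambda^2/\beta\le\lambda/v$, so we may assume $v\lambda\ge4$. Choose $G$ with $b_G=n_G\beta$ and put $t=\beta/v-\lambda$. Let $J$ be the set of sites of $G$ at distance greater than $\beta-v\lambda/2$ from the initial position of each front of $G$. Then $|J|\ge v\lambda/2$. By \eqref{eq:conc}, no front of $G$ reaches $J$ by time $t$, except with probability $Ce^{-c\lambda^2/\beta}$. In that case $J$ is occupied in $\s_t$, by Lemma \ref{lem:cluster}. Under $\pi$, the deterministic set $J$ is occupied with probability at most $p^{|J|}\le e^{-c\lambda^2/\beta}$.
\end{proof}

\subsection{The profile}

\begin{proof}[Proof of \eqref{eq:main1}]
The inequality is trivial for $t\le(\log L)^{30}$ if $C\ge1$. For bounded $L$, both $d_\s(t)$ and one minus the product decay exponentially in $t$, so we may assume that $L$ is large. Then \eqref{eq:main2} gives $d(CL)\le1/4$, and submultiplicativity gives $d(t)\le2e^{-ct/L}$. For $t>L^2$ this is at most $2e^{-c\sqrt t}$, while the product is at least $1-Le^{-ct}$. We may therefore assume
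\[
(\log L)^{30}\le t\le L^2.
\]
Set
\[
k=\lceil t^{1/20}\rceil,\qquad w=t^{9/20},\qquad\Delta=t^{3/5},\qquad\varepsilon=(\log L)^{3/2}t^{-1/20}.
\]
Note that $k\le\sqrt{\Delta k}=o(w)$ and $\sqrt{tk}=o(\Delta)$. We call a quantity \emph{negligible} if it is $O(e^{-ck})$. Since $k\ge(\log L)^{3/2}$, a sum of polynomially many (in $L$) negligible terms is negligible, and it is $O(\varepsilon)$.

\medskip\noindent\emph{Step 1: the relevant clusters.}
Let $a_G=b_G-n_Gvt$. By \eqref{eq:conc}, the event
\[
\mathcal A=\big\{|Z_r^e-vr|\le\sqrt{tk}\ \text{ for all }r\le t\text{ and all fronts }e\big\}
\]
fails with negligible probability. Suppose that some $G$ has $a_G>3\sqrt{tk}$. Then $\min_{r\le t}W_G(r)\ge k$ on $\mathcal A$, so $1-d_\s(t)$ is negligible by Lemma \ref{lem:sandwich}. The product in \eqref{eq:main1} is negligible too, and we are done. Assume now that there is no such cluster.

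If $a_G<-3\sqrt{tk}$, then $\tau_G\le t-C_0k$ on $\mathcal A$, and the corresponding factor in \eqref{eq:main1} differs negligibly from $1$. Only the clusters in
\[
\G=\{G:\ |a_G|\le3\sqrt{tk}\}
\]
remain. If $\G$ is empty, Lemma \ref{lem:sandwich} concludes the proof. From now on we consider only the fronts of the clusters in $\G$.

\medskip\noindent\emph{Step 2: conditionally independent increments.}
Put $t_0=40\Delta/v$ and $t_j=t_0+j\Delta$, and let $N$ be the largest integer with $t_N\le t-t_0$. On $\mathcal A$, for $G\in\G$ and each front $e$ of $G$,
\begin{equation}\label{eq:sep}
W_G(r)\ge39\Delta\quad\text{for }r\le t_N,\qquad Z_r^e\ge39\Delta\quad\text{for }t_0\le r\le t_N.
\end{equation}
Surround each front at time $t_{j-1}$ by a window of radius $2\lceil8\Delta\rceil$. By \eqref{eq:sep}, on $\mathcal A$ each window lies inside the initial cluster of its front, and the windows are pairwise disjoint.

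Restart each auxiliary process from its state at time $t_{j-1}$ and run it for a time $\Delta$, as follows. If the windows are disjoint, it uses the original marked clocks in its own window and fresh independent ones elsewhere. Otherwise it uses fresh independent clocks everywhere. Let $\zeta_j^e$ be the advance of its front, and let $\mathcal F_j$ be generated by all the clocks, original and fresh, up to time $t_j$.

Given $\mathcal F_{j-1}$, the variables $(\zeta_j^e)_e$ are independent, and each is distributed as $Z_\Delta$ for some initial configuration. By Lemma \ref{lem:speed}(a) and the bound on the jumps of a front, $\zeta_j^e=Z^e_{t_j}-Z^e_{t_{j-1}}$ for all $j$ and $e$, except with negligible probability. Define
\[
Y_{j,G}=\sum_{e\text{ front of }G}(\zeta_j^e-v\Delta),\qquad x_G=a_G-\sum_{j=1}^NY_{j,G},\qquad x^*=\max_{G\in\G}x_G.
\]
The intervals $[0,t_0]$ and $[t_N,t]$ have length $O(\Delta)$. Applying \eqref{eq:conc} on them, we find that, except with negligible probability,
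\[
|W_G(r)-x_G-n_Gv(t-r)|\le4\sqrt{\Delta k}\qquad\text{for all }G\in\G,\ r\in[t_N,t].
\]
Suppose that this event and $\mathcal A$ both hold. If $x^*>w$, then some $G$ has $\min_{r\le t}W_G(r)\ge k$, in view of \eqref{eq:sep}. If $x^*\le-w$, then $\tau\le t-C_0k$. Lemma \ref{lem:sandwich} therefore gives
\begin{equation}\label{eq:dx}
\P(x^*\le-w)-C\varepsilon\le1-d_\s(t)\le\P(x^*\le w)+C\varepsilon.
\end{equation}

\medskip\noindent\emph{Step 3: Gaussian replacement.}
By \eqref{eq:moments}, \eqref{eq:conc} and conditional independence, the vectors $Y_j=(Y_{j,G})_{G\in\G}$ satisfy the hypotheses of Lemma \ref{lem:lind} with
\[
\Sigma=\operatorname{diag}(n_Gs^2\Delta),\qquad a_1=C,\qquad a_2=C\sqrt\Delta,\qquad a_3=C(\Delta\log L)^{3/2}.
\]
For $a_3$ we used a union bound over the fronts and $\log L\le\Delta$. As in Gaussian approximation for maxima \cite{CCK}, we choose a smoothing whose derivative bounds do not depend on the dimension:
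\[
\psi_y(x)=e^{-S},\qquad S=\sum_{G\in\G}e^{(x_G-y)/w}.
\]
For $r\le3$, the absolute values of its partial derivatives of order $r$ sum to at most $w^{-r}(S+3S^2+S^3)e^{-S}\le Cw^{-r}$. Let $x'=(a_G)_{G\in\G}-\sum_jY'_j$. Since $N\le t^{2/5}$, Lemma \ref{lem:lind} gives, for every $y$,
\[
|\E\psi_y(x)-\E\psi_y(x')|\le Ct^{2/5}\Big(\frac1w+\frac{\sqrt\Delta}{w^2}+\frac{(\Delta\log L)^{3/2}}{w^3}\Big)\le C\varepsilon.
\]
Moreover, for every vector $x$,
\[
\one\{\max_Gx_G\le y-3w\log L\}-L^{-2}\le\psi_y(x)\le\one\{\max_Gx_G\le y+3w\log L\}+L^{-2}.
\]
The coordinates of $x'$ are independent Gaussians with means $a_G$ and variances $n_Gs^2N\Delta$. Since $t-N\Delta=O(\Delta)$, we can raise these variances to $n_Gs^2t$ by adding independent Gaussians, which are all at most $w$ in absolute value except with negligible probability. The maximum of the resulting vector has distribution function
\[
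\Psi(y)=\prod_{G\in\G}\Phi(z_G),\qquad z_G=\frac{y-a_G}{s\sqrt{n_Gt}}.
\]
Combining these facts with \eqref{eq:dx}, we obtain
\begin{equation}\label{eq:dPsi}
\Psi(-8w\log L)-C\varepsilon\le1-d_\s(t)\le\Psi(8w\log L)+C\varepsilon.
\end{equation}

\medskip\noindent\emph{Step 4: removing the smoothing.}
We have
\[
\Psi'(y)\le\frac1{s\sqrt t}\sum_G\Phi'(z_G)\prod_{G'\ne G}\Phi(z_{G'}).
\]
The terms with $z_G\ge\sqrt{2\log L}$ contribute at most $1$ to the sum. For the others, use the bound $\Phi'(z)\le(1+z_+)(1-\Phi(z))$, together with $\sum_G(1-\Phi(z_G))\prod_{G'\ne G}\Phi(z_{G'})\le1$. It follows that $\Psi'\le C\sqrt{(\log L)/t}$. By \eqref{eq:dPsi},
\[
|1-d_\s(t)-\Psi(0)|\le C\varepsilon+C\,\frac{w(\log L)^{3/2}}{\sqrt t}\le C\varepsilon.
\]
By Step 1, $\Psi(0)$ differs negligibly from the product in \eqref{eq:main1}. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\subsection{Conclusion}

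\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
Let $t=L/(nv)+\lambda\sqrt L$. The error in \eqref{eq:main1} tends to zero, uniformly in $\s$. Every cluster has $n_G\ge n$. If $n_G>n$ or $b_G\le L/2$, the corresponding factor is at least $1-e^{-cL}$ for large $L$. At most one cluster remains, and its factor is at least
\[
\Phi\Big(\frac{nvt-L}{s\sqrt{nt}}\Big)=\Phi\Big(\frac{nv^{3/2}}s\,\lambda\Big)+o(1).
\]
For each boundary condition there is a configuration having a cluster with $n_G=n$ and $b_G\ge L-1$. It attains this value in the limit.
\end{proof}

\appendix
\section{Convergence behind the front}\label{sec:app}

We prove Theorem \ref{thm:ergo} with the two-stage coupling developed in \cite{B13,GLM} for the East model and in \cite{BDT,E} for FA-1f. The first stage matches the two configurations far behind the front. The second matches them near the front, while three clocks stay silent. Sections \ref{sec:3} and \ref{sec:4} make this possible for all $q$.

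Let $C_2=\max(C_0,1/(2\uv))$, $C_3=\max(2C_0,2/\theta)$ and $\alpha=1/(12C_0C_3)<1/4$. For large $t$, put
\[
k=\lceil t^\alpha\rceil,\quad k'=\lceil C_3\log k\rceil,\quad\Delta_1=C_2k,\quad\Delta_2=C_0k',\quad\Delta=\Delta_1+\Delta_2,\quad\ell=\lceil16\Delta_1\rceil.
\]
Then $\ell\ge8\Delta$. Below, $o(1)$ refers to $t\to\infty$ and is uniform in the configurations. For an integer $R\in[\uv t/4,\uv t/2]$, we say that $\om\in LO_0$ is \emph{$R$-good} if it belongs to $\h([0,R],k)$ and has no frozen site in $[0,R]$.

\begin{lem}\label{lem:attempt}
If $t$ is large and $\om,\om'$ are $R$-good, then
\[
\|\tilde\mu_\Delta^\om-\tilde\mu_\Delta^{\om'}\|_{[0,R-3\ell]}\le1-a,\qquad\text{where }a=\frac q4e^{-3\Delta_2}\ge ct^{-1/4}.
\]
\end{lem}

\begin{proof}
\emph{First stage.} Run two further processes from the restrictions of $\om$, one on $(-\infty,2\ell]$ and one on $[2\ell+1,R]$, with empty boundaries and the original marked clocks. They are independent. By Lemma \ref{lem:speed}, the following holds at time $\Delta_1$ with probability $1-o(1)$: the front of the first process equals $X_{\Delta_1}$ and lies in $(-\ell,\ell)$, and the second process agrees with $\om_{\Delta_1}$ on $[3\ell+1,R-\ell]$. By Proposition \ref{prop:relax}, the law of the second process is within $o(1)$ of $\mu$. An independent translation preserves $\mu$, so
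\[
\|\tilde\mu^\om_{\Delta_1}-\mu\|_{[4\ell,R-2\ell]}=o(1).
\]
Next, apply \eqref{eq:behind} on $[X_{\Delta_1},0]$ and Lemma \ref{lem:zeros} at each site of $[0,5\ell]$. Since $k\le2\uv\Delta_1$ and $\ell e^{-\theta k'}=o(1)$, we find that $\tilde\om_{\Delta_1}\in\h([0,4\ell],k')$ with probability $1-o(1)$.

The same statements hold for $\om'$. We can therefore couple $\eta=\tilde\om_{\Delta_1}$ and $\eta'=\tilde\om'_{\Delta_1}$ so that, with probability $q-o(1)\ge q/2$:
\begin{itemize}
\item they agree on $[4\ell,R-2\ell]$ and are empty at $4\ell$;
\item both belong to $\h([0,4\ell],k')$ and have no frozen site in $[0,R-2\ell]$.
\end{itemize}

\emph{Second stage.} Start from such a pair. Condition on the event that the clocks at $-1$, $0$ and $4\ell$ do not ring during a time $\Delta_2$, which has probability $e^{-3\Delta_2}$. The front then stays at $0$. The parts on $[1,4\ell-1]$ and to the right of $4\ell$ evolve independently, with empty boundaries at $0$ and $4\ell$.

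By Proposition \ref{prop:relax}, applied with $k'$, the final law on $[1,4\ell-1]$ is within $o(1)$ of $\mu$, both from $\eta$ and from $\eta'$. By Lemma \ref{lem:speed}(a), the two final laws on $[4\ell,R-3\ell]$ are within $o(1)$ of each other. The two conditional laws on $[0,R-3\ell]$ are thus at distance at most $1/2$. Hence
\[
\|\tilde\mu_{\Delta_2}^\eta-\tilde\mu_{\Delta_2}^{\eta'}\|_{[0,R-3\ell]}\le1-\tfrac12e^{-3\Delta_2}.
\]
Averaging over the coupling of the first stage proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergo}]
Let $\om,\om'\in LO_0$ be arbitrary, let $t$ be large, and put $N=\lfloor\sqrt t\rfloor$. For $0\le n\le N$, define
\[
t_n=t-(N-n)\Delta,\qquad R_n=\lfloor\uv t/2\rfloor-1-3\ell n,\qquad\delta_n=\|\tilde\mu_{t_n}^\om-\tilde\mu_{t_n}^{\om'}\|_{[0,R_n]}.
\]
Since $N\ell=o(t)$, we have $t_n\ge t/2$ and $R_n\ge\uv t/4$. By \eqref{eq:behind}, both $\tilde\om_{t_n}$ and $\tilde\om'_{t_n}$ are $R_n$-good, except with probability $Ce^{-ck}$.

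Couple these two configurations so that they agree on $[0,R_n]$ with probability $1-\delta_n$. When they agree, use Lemma \ref{lem:speed}(b) with $r=\ell$ on the next time interval. When they disagree and are both good, use Lemma \ref{lem:attempt}. This gives
\[
\delta_{n+1}\le(1-a)\delta_n+Ce^{-ck},
\]
and therefore $\delta_N\le e^{-aN}+CNe^{-ck}\le Ce^{-ct^\alpha}$.

A stationary law $\nu$ exists by compactness and the Feller property. Integrating over $\om'$ with respect to $\nu$ gives the stated bound, which in turn implies uniqueness.
\end{proof}

\end{document}
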